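# Singularities of the base of a local Lagrangian fibration

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the base of a locally projective Lagrangian fibration on a holomorphic symplectic manifold has only quotient singularities. Neither compactness nor algebraicity is assumed. It follows that the base has no isolated singular points, which removes the quotient hypothesis from a theorem of Müller and Xu. We also show that only finitely many analytic types of singularities occur in each dimension.

## 1. Introduction

Let $(M,\sigma)$ be a holomorphic symplectic manifold of dimension $2n$. A *Lagrangian fibration* is a proper surjective holomorphic map $f\colon M\to X$ with connected fibres onto a normal complex space, such that every irreducible component of every fibre is Lagrangian. **Throughout, Lagrangian fibrations are assumed projective locally over $X$.** This is the setting of [MX].

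### Previous results

Müller and Xu proved that $X$ is smooth if it has only isolated *quotient* singularities [MX, Theorem 1.3]. They deduced that $X$ is smooth if $n=2$, extending work of Ou [Ou] and Huybrechts–Xu [HX], and also if $n=3$ and $X$ is terminal. They left general isolated singularities open, already for $n=3$ [MX, Remark 3.3]. A conjecture of Gurjar on equidimensional images of smooth germs predicts that $X$ always has quotient singularities; see [MX, Remark 2.2].

More is known when $M$ is a *compact* irreducible holomorphic symplectic manifold. A recent preprint of OpenAI [OAI] proves that $X\cong\mathbb P^n$ in that case. Its first stage shows that $X$ has quotient singularities. That argument is global: a non-quotient point gives a projective stratum of Euler characteristic zero, which is then excluded using deformations, periods and monodromy of the compact manifold. Liu [Liu] gave a shorter proof of the second stage, from quotient singularities to $\mathbb P^n$; see also [Kim].

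### The new result

**Theorem 1.1.** *Let $f\colon M\to X$ be a Lagrangian fibration with $\dim X=n\ge 1$, and let $x\in X$.*

*(a) The germ $(X,x)$ is isomorphic to $(\mathbb C^n/G,0)$ for a finite group $G\subset \mathrm{GL}_n(\mathbb C)$ without reflections.*

*(b) Every element of $G$ has eigenvalue $1$. Hence $\operatorname{Sing}X$ has no isolated points. In particular, if $X$ has only isolated singularities, of any kind, then $X$ is smooth.*

*(c) Every eigenvalue of an element of $G$ has order at most $N_n=\max\{N:\varphi(N)\le 2n\}$, where $\varphi$ is Euler's function. For each $n$, only finitely many germs $(X,x)$ occur up to isomorphism.*

Part (a) is the main result. It proves Gurjar's conjecture for bases of Lagrangian fibrations, and to my knowledge it is new for every $n\geq3$. Part (b) follows from (a) and [MX, Theorem 3.1]. Part (a) also gives a local proof of the first stage of [OAI].

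Singular bases do occur, and the singular locus can be a curve for every $n\ge3$. As in [MX, Example 4.1], let $E$ be an elliptic curve and $\tau\in E$ a point of order two. Divide $E^{n-1}\times E\times\mathbb C^{n-1}\times\mathbb C$ by $(u,w,s,t)\mapsto(-u,w+\tau,-s,t)$. The quotient is a Lagrangian fibration over $(\mathbb C^{n-1}/\pm1)\times\mathbb C$.

### Method and credit

Sections 3 and 4 show that the modules of even and odd reflexive forms on $X$ are isomorphic. Section 5 deduces that, on a quasi-étale cover, some vector field moves $x$. Section 6 performs a symplectic reduction at a general point of its orbit. This produces a Lagrangian fibration of smaller dimension, and (a) follows by induction.

Three ideas in Sections 3–5 come from the strategy of [OAI]:

* base change with coefficient modules;
* Frobenius growth as a way to make Euler characteristics vanish;
* a reductive group attached to cotangent tensors, with special linear and symplectic blocks forced by the obstruction to a connection.

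In the compact setting of [OAI], these ideas already exclude a zero-dimensional non-quotient stratum. I prove the local analytic statements needed here, and use no result of [OAI]. The main new ingredient is the reduction in Section 6, which handles positive-dimensional strata without global geometry.

## 2. Preliminaries

We work with germs over a point of $X$ and shrink $X$ freely. Put $R=\mathcal O_{X,x}$, with maximal ideal $\mathfrak m$, and let $\Omega^{[i]}$ be the $R$-module of reflexive $i$-forms.

Let $X^\circ\subset X_{\rm reg}$ be the connected dense open set over which $f$ is a submersion. The fibre $A$ over $b\in X^\circ$ is an abelian variety, and $\sigma$ identifies $\operatorname{Lie}A$ with $T_b^*X$. For a holomorphic function $h$ on $X$, let $\xi_h$ be the Hamiltonian vector field of $h\circ f$. It kills all functions pulled back from $X$, so its flow preserves every fibre and is complete.

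We use the following standard facts.

**(2.1) Projectivity.** A proper map from a manifold is locally projective if and only if, locally over the target, the source has a Kähler form with integral class. Indeed, such a form is the curvature of a Hermitian holomorphic line bundle, and positive line bundles are relatively ample. We fix such a form $\omega$ on $M$.

**(2.2) Slices.** A general smooth $n$-dimensional germ $Y$ through a point of $f^{-1}(x)$ gives a finite surjection $\pi\colon(Y,0)\to(X,x)$. Put $S=\mathcal O_{Y,0}$. The trace splits the inclusion $R\subset S$, so $R$ is Cohen–Macaulay. Reflexive forms on $X$ pull back to holomorphic forms on $Y$, by Hartogs' theorem. A closed reflexive $1$-form is exact: take the normalised trace of a primitive on $Y$.

**(2.3) Quasi-étale covers.** These are finite covers by normal germs that are étale in codimension one. The complement of a codimension two analytic subset of a ball is simply connected, so $\pi$ factors through every quasi-étale cover. Their degrees are therefore bounded. One of maximal degree is Galois and has no nontrivial quasi-étale cover itself.

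For any quasi-étale cover $X'\to X$, the normalised pullback $M'\to M$ is étale, by equidimensionality and purity. Thus $M'\to X'$ is again a Lagrangian fibration, as in [MX, §3.1].

**(2.4) Finite quotients.** A finite quotient of a quotient singularity is a quotient singularity. To see this, lift the group action to the smooth maximal quasi-étale cover and linearise.

**(2.5) Direct images.** Let $g\colon W\to B$ be a projective surjection from a connected complex manifold to an irreducible reduced complex space. Then the sheaves $R^ig_*K_W$ are torsion-free [Kol, Tak]. In particular, they vanish for $i>0$ when $g$ is bimeromorphic. For a Lagrangian fibration, $(R^if_*\mathcal O_M)_x\cong\Omega^{[i]}$ by [Mat] and [MX, Corollary 2.4].

**(2.6) Flows.** A derivation $\theta$ of $R$ has a local holomorphic flow on $X$. If $h\in\mathfrak m$ and $\theta(h)$ is a unit, the flow gives an isomorphism of germs $X\cong\{h=0\}\times(\mathbb C,0)$ [Fis, Chapter 2].

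## 3. Base change

The map $f$ is not flat over singular points of $X$. Nevertheless its cohomology commutes with base change. In this section all cohomology groups are germs over $x$, and finite $R$-modules are identified with germs of coherent sheaves. All pullbacks and tensor products are underived.

**Proposition 3.1.** *For every finite $R$-module $N$ and every $k$,*
$$H^k(M,f^*N)\cong \Omega^{[k]}\otimes_RN .$$

*Proof.* By (2.5), it suffices to show that the $R$-linear functor $T^k(N)=H^k(M,f^*N)$ is right exact. The fibres of $f$ have dimension $n$, so coherent cohomology on $M$ vanishes in degrees greater than $n$. Hence $N\mapsto H^n(M,\mathcal E\otimes f^*N)$ is right exact for every vector bundle $\mathcal E$. We show that $T^k$ is a retract of such a functor.

**Step 1: correspondences.** Let $Z\subset M\times M$ be the closure of the part of $M\times_XM$ over $X^\circ$. It is irreducible of dimension $3n$ and contains the diagonal $\Delta$. The projections $p_1,p_2\colon Z\to M$ are proper, with fibres of dimension at most $n$.

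Choose a projective resolution $\nu\colon\widetilde Z\to Z$ that is an isomorphism over $X^\circ$ and makes the strict transform $\widetilde\Delta$ smooth. Put $\mathcal K=\nu_*K_{\widetilde Z}$. By (2.5), $R\nu_*K_{\widetilde Z}=\mathcal K$, and $H^n(Z,\mathcal K)$ is a torsion-free $R$-module.

The trace of $p_2\nu$ gives a map $R^np_{2*}\mathcal K\to K_M\cong\mathcal O_M$, where $\sigma^n$ trivialises $K_M$. On coherent sheaves $R^jp_{2*}$ vanishes for $j>n$. So for coherent $\mathcal G$ on $M$, right exactness gives $R^np_{2*}(\mathcal K\otimes p_2^*\mathcal G)=R^np_{2*}\mathcal K\otimes\mathcal G$. Truncation followed by the trace defines a morphism in the derived category of $\mathcal O_M$-modules,
$$\operatorname{tr}\colon Rp_{2*}(\mathcal K\otimes p_2^*\mathcal G)[n]\longrightarrow\mathcal G .$$
It is natural in $\mathcal G$ and compatible with tensoring by vector bundles.

Since $p_1^*f^*N=p_2^*f^*N$, each $u\in H^n(Z,\mathcal K)$ defines a natural endomorphism of $T^k$:
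$$u_N(\alpha)=\operatorname{tr}(u\cup p_1^*\alpha).$$

**Step 2: the diagonal acts as the identity.** Pull back $\sigma^n$ to $\widetilde\Delta$ and apply the Gysin map
$$H^0(\widetilde\Delta,K_{\widetilde\Delta})\to H^n_{\nu^{-1}\Delta}(\widetilde Z,K_{\widetilde Z})=H^n_\Delta(Z,\mathcal K).$$
Call the resulting class $\delta$, and use the same letter for its image in $H^n(Z,\mathcal K)$.

Let $\iota\colon M\to Z$ be the diagonal embedding and let $\mathcal G=f^*N$. Write $\iota^!=\iota^{-1}R\underline\Gamma_\Delta$. Because $\delta$ has support in $\Delta$, the map $\delta_N$ is induced by the composite
$$\mathcal G\to\iota^{-1}p_1^*\mathcal G\xrightarrow{\ \delta\cup\ }\iota^!(\mathcal K\otimes p_2^*\mathcal G)[n]\to Rp_{2*}(\mathcal K\otimes p_2^*\mathcal G)[n]\xrightarrow{\operatorname{tr}}\mathcal G$$
in the derived category of sheaves of $\mathbb C$-vector spaces on $M$. Its source and target are sheaves in degree zero. It is therefore an ordinary sheaf endomorphism $\epsilon_N$, natural in $N$.

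Over $X^\circ$ the map $p_2$ is smooth, and the trace is a left inverse to the Gysin map of its section $\Delta$. Thus $\epsilon_R\colon\mathcal O_M\to\mathcal O_M$ is the identity on a dense open set, hence everywhere. A surjection $R^m\to N$ gives a surjection of sheaves $\mathcal O_M^m\to f^*N$. By naturality $\epsilon_N=\mathrm{id}$, so $\delta_N=\mathrm{id}$ for every $N$.

**Step 3: product classes.** For $0\le i\le n$, put $\mathcal E_i=\Omega_M^{n+i}$ and $\mathcal F_i=\Omega_M^{2n-i}$. Consider the Dolbeault classes
$$\beta_i=[\sigma^i\wedge\omega^{n-i}]\in H^{n-i}(M,\mathcal E_i),\qquad\gamma_i=[\sigma^{n-i}\wedge\omega^i]\in H^i(M,\mathcal F_i).$$
Wedge product on $\widetilde Z$ gives a map $p_1^*\mathcal E_i\otimes p_2^*\mathcal F_i\to\mathcal K$. Let $v_i\in H^n(Z,\mathcal K)$ be the image of $p_1^*\beta_i\cup p_2^*\gamma_i$. By the projection formula, $(v_i)_N$ is, up to sign, the composite
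$$T^k(N)\xrightarrow{\beta_i\cup}H^{n+k-i}(M,\mathcal E_i\otimes f^*N)\xrightarrow{\operatorname{tr}\circ p_1^*}H^{k-i}(M,\mathcal F_i^\vee\otimes f^*N)\xrightarrow{\gamma_i\cup}T^k(N).$$
The second group vanishes if $k>i$, and the third vanishes if $k<i$. If $k=i$, the second group is a right exact functor of $N$. It therefore remains to show that $\delta$ is a linear combination of the $v_i$.

**Step 4: comparison on smooth fibres.** By torsion-freeness, it suffices to do this over $X^\circ$, with constant coefficients. There the $n$-th direct image of $\mathcal K$ is a vector bundle. Its fibre at $b$ is $H^n(A\times A,K_Z|_{A\times A})$, where $A=f^{-1}(b)$. By the Künneth formula and Serre duality, the action of correspondences identifies this space with $\bigoplus_k\operatorname{End}H^k(A,\mathcal O_A)$. The class $\delta$ corresponds to the identity.

Choose linear coordinates $z_j$ on $A$ in which $\omega|_A$ is cohomologous to $\sqrt{-1}\sum dz_j\wedge d\bar z_j$. Choose coordinates $t_j$ at $b$ such that $\sigma=\sum dt_j\wedge dz_j$ along $A$, modulo terms $dt_j\wedge dt_l$. Write $w_j$ for the coordinates $z_j$ on the second copy of $A$. Along $A\times A$ we have
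$$p_1^*\sigma^i\wedge p_2^*\sigma^{n-i}=i!\,(n-i)!\sum_{|I|=i}\pm\, dt_1\wedge\dots\wedge dt_n\wedge dz_I\wedge dw_{I^c}.$$
Every $dt_j$ occurs in each term, so the restriction of $v_i$ depends on $\omega$ only through the class of $\omega|_A$. That restriction is thus a nonzero universal constant times
$$(dt\wedge dz\wedge dw)\otimes\sum_{|I|=i}\pm\, d\bar z_{I^c}\wedge d\bar w_I ,$$
where $dt,dz,dw$ denote the top exterior products.

For $|I|=i$, this class sends $d\bar z_I$ to $c_i\,d\bar w_I$, where $c_i$ is a nonzero universal constant times $\int_A\omega^n$. The scalar does not depend on $I$, because the computation is invariant under simultaneous permutation of the indices. It does not depend on $b$ either. Hence $\delta=\sum_i c_i^{-1}v_i$. ∎

## 4. Euler characteristics

**Proposition 4.1.** *Let $k$ be $\mathbb C$ or an algebraically closed field of positive characteristic. Let $P=k[[x_1,\dots,x_n]]$, with maximal ideal $\mathfrak n$. Let $\mathcal M$ be a flat projective $P$-scheme with closed fibre $\mathcal M_0$. Let $R$ be a finite free $P$-algebra with a $P$-algebra map $R\to H^0(\mathcal M,\mathcal O)$. Assume that:*

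1. *$\mathcal M_0$ is connected of pure dimension $n$, and $\chi(\mathcal O_{\mathcal M_0})=0$;*
2. *$\mathcal M$ is regular;*
3. *$R/\mathfrak nR\to H^0(\mathcal M_0,\mathcal O)$ is bijective.*

*Then $\chi(N\otimes_R\mathcal O_{\mathcal M})=0$ for every $R$-module $N$ of finite length.*

*Proof.* By (3) and cohomology and base change over $P$, we have $R=H^0(\mathcal M,\mathcal O)$. Since $\mathcal M$ is regular and connected, $R$ is a complete local domain of dimension $n$, with residue field $k$. Write $\mathfrak m$ for its maximal ideal. Put $F=(\mathcal M_0)_{\rm red}$ and $N_{\mathcal M}=N\otimes_R\mathcal O_{\mathcal M}$.

In Steps 1–3, assume $\operatorname{char}k=p>0$. Let $\mathsf K$ be the Grothendieck group of coherent sheaves on $\mathcal M$ supported on $F$, tensored with $\mathbb Q$.

**Step 1: there is a finite set $\Sigma\subset\mathsf K$ such that every $[N_{\mathcal M}]$ is a sum of $\operatorname{length}N$ elements of $\Sigma$.**

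For $a\in N$ with $\mathfrak ma=0$, let $J(N,a)\subset\mathcal O_{\mathcal M}$ be the annihilator of the section $a\otimes1$ of $N_{\mathcal M}$. There is an exact sequence
$$0\to\mathcal O_{\mathcal M}/J(N,a)\to N_{\mathcal M}\to(N/Ra)_{\mathcal M}\to0 .$$
Let $\mathcal L$ be the lattice of ideal sheaves generated by all the $J(N,a)$ under finite sums and intersections. Its smallest element is $\mathfrak m\mathcal O_{\mathcal M}$ and its largest is $\mathcal O_{\mathcal M}$. It suffices to show that the classes $[\mathcal O_{\mathcal M}/J]$, for $J\in\mathcal L$, form a finite set.

Let $B$ be the absolute integral closure of the domain $R[[t_1,\dots,t_n]]$. Let $z\in F$ be a closed point. Lifting a system of parameters of $\mathcal O_{\mathcal M_0,z}$ makes $\widehat{\mathcal O}_{\mathcal M,z}$ a finite extension of $R[[t_1,\dots,t_n]]$. Its absolute integral closure is therefore isomorphic to $B$ as an $R$-algebra. In characteristic $p$, the absolute integral closure of a complete regular local ring is faithfully flat over it [HH]. So for every $z$ we obtain a faithfully flat $R$-algebra map $\mathcal O_{\mathcal M,z}\to B$.

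Flat extension preserves annihilators of elements, finite sums and finite intersections. In particular, $J(N,a)_zB$ is the annihilator of $a\otimes 1\in N\otimes_RB$. It follows that for each $J\in\mathcal L$ the ideal $J_zB$ is independent of $z$. By faithful flatness, if $J\subsetneq J'$ in $\mathcal L$, then $J'/J$ has support all of $F$.

The length of a chain in $\mathcal L$ is therefore at most the length of $\mathcal O_{\mathcal M}/\mathfrak m\mathcal O_{\mathcal M}$ at a generic point of $F$. The Jordan–Hölder theorem applies in $\mathcal L$, because Schreier refinement uses only sums and intersections. So all maximal chains in $\mathcal L$ have the same successive quotients, up to order and isomorphism. Each $[\mathcal O_{\mathcal M}/J]$ is the sum of a sublist of this fixed finite list. This proves Step 1.

**Step 2: $[N_{\mathcal M}]$ is a Frobenius eigenvector.** The absolute Frobenius $\Phi$ of the regular scheme $\mathcal M$ is flat, so $\Phi^*$ acts on $\mathsf K$. Let $W\subset F$ be integral, closed and of codimension $c$ in $\mathcal M$. Then $\Phi^*\mathcal O_W$ has support $W$ and generic length $p^c$. Thus $\Phi^*$ acts by $p^c$ on the $c$-th graded piece of the filtration by codimension of support. Consequently
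$$\mathsf K=\bigoplus_{c=n}^{2n}\mathsf K_c,\qquad \mathsf K_c=\ker(\Phi^*-p^c),$$
and an element of $\mathsf K_n$ is determined by its lengths at the generic points of $F$.

Put $q=p^e$, and let $N_e$ be the $e$-th Frobenius pullback of $N$ over $R$. Then $\operatorname{length}N_e=O(q^n)$ and $\Phi^{e*}N_{\mathcal M}=(N_e)_{\mathcal M}$. Write $[N_{\mathcal M}]=\sum\kappa_c$ with $\kappa_c\in\mathsf K_c$. For any linear form $\lambda\colon\mathsf K\to\mathbb Q$, Step 1 gives
$$\sum_c q^c\lambda(\kappa_c)=O(q^n).$$
Hence $\kappa_c=0$ for $c>n$. That is, $[N_{\mathcal M}]\in\mathsf K_n$.

**Step 3: generic lengths.** Let $z$ be a general closed point of a component $F_j$ of $F$. Then $F$ is smooth at $z$, and both $N_{\mathcal M}$ and $\mathcal O_{\mathcal M_0}$ are Cohen–Macaulay there. Let $S_j$ be the quotient of $\widehat{\mathcal O}_{\mathcal M,z}$ by lifts of regular parameters of $F$ at $z$. It is a regular local ring of dimension $n$, finite over $R$ of some rank $d_j>0$. The generic length of $N_{\mathcal M}$ along $F_j$ equals $\operatorname{length}(N\otimes_RS_j)$. The same holds with $R/\mathfrak nR$ in place of $N$.

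There are $R$-linear maps $R^{d_j}\to S_j$ and $S_j\to R^{d_j}$ with torsion cokernels. For a finite torsion module $C$, we have $\operatorname{length}(N_e\otimes C)=O(q^{n-1})$. As $S_j$ is regular, we obtain the usual Hilbert–Kunz estimate
$$q^n\operatorname{length}(N\otimes S_j)=\operatorname{length}(N_e\otimes S_j)=d_j\operatorname{length}N_e+O(q^{n-1}).$$
So the generic length along $F_j$ is $d_j\,e(N)$, where $e(N)=\lim q^{-n}\operatorname{length}N_e$ does not depend on $j$. Applying this and Step 2 to both $N$ and $R/\mathfrak nR$ gives
$$[N_{\mathcal M}]=\frac{e(N)}{e(R/\mathfrak nR)}\,[\mathcal O_{\mathcal M_0}].$$
By (1), $\chi(N_{\mathcal M})=0$.

**Step 4: the case $k=\mathbb C$.** Choose $m\ge2$ with $\mathfrak n^mN=0$, and present $N$ by a matrix over $R/\mathfrak n^mR$. Given flatness and (1), condition (2) says that $\mathcal M\otimes P/\mathfrak n^2$ has embedding dimension at most $2n$ at each closed point. So conditions (1)–(3) and the number $\chi(N_{\mathcal M})$ depend only on the data modulo $\mathfrak n^m$.

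The flat projective scheme, the finite free algebra, the algebra map and a lift of the matrix all descend to a finitely generated $\mathbb Z[x]$-subalgebra $D\subset\mathbb C[[x]]$ [EGA, §8 and 11.2.6]. By Artin approximation [Art, Theorem 1.10], there is a $\mathbb Z[x]$-algebra map from $D$ to the algebraic power series that agrees with the inclusion modulo $\mathfrak n^m$.

Finitely many algebraic power series lie in a single pointed étale neighbourhood of the origin, and this neighbourhood spreads out. The new map therefore lands in $D_0[[x]]$ for some finitely generated subring $D_0\subset\mathbb C$. Pull the data back to $D_0[[x]]$. Modulo $(x)^m$ they are of finite type over $D_0$, and extending scalars to $\mathbb C$ recovers the original data modulo $\mathfrak n^m$.

Now apply generic flatness, generic base change and constructibility. After inverting a nonzero element of $D_0$, conditions (1) and (3), the bound on embedding dimensions, and the value of $\chi(N_{\mathcal M})$ persist at every geometric point of $\operatorname{Spec}D_0$. Choose such a point $D_0\to\overline{\mathbb F}_p$, and apply Steps 1–3 over $\overline{\mathbb F}_p[[x]]$. ∎

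We return to the Lagrangian fibration and to $R=\mathcal O_{X,x}$.

**Corollary 4.2.** *If $n\geq 1$, there is an isomorphism of $R$-modules*
$$\bigoplus_{i\text{ even}}\Omega^{[i]}\cong\bigoplus_{i\text{ odd}}\Omega^{[i]}.\tag{$*$}$$

*Proof.* Choose a finite map $(X,x)\to(\mathbb C^n,0)$. By (2.2), $\widehat R$ is free over $P=\mathbb C[[x_1,\dots,x_n]]$. The composite $M\to\mathbb C^n$ is an equidimensional map of manifolds, hence flat, and it is projective over a neighbourhood of $0$. By GAGA and Grothendieck's existence theorem, its completion over $0$ comes from a regular flat projective $P$-scheme $\mathcal M$.

The general fibre of the composite is a disjoint union of abelian varieties, so $\chi(\mathcal O_{\mathcal M_0})=0$. Condition (3) is Proposition 3.1 in degree zero. Propositions 3.1 and 4.1 now give
$$\sum_i(-1)^i\operatorname{length}(\Omega^{[i]}\otimes_RN)=0$$
for all $N$ of finite length.

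Call the two sides of $(*)$ $E$ and $E'$. By Matlis duality, $\operatorname{Hom}(E,N)$ and $\operatorname{Hom}(E',N)$ have the same length for all such $N$. Over a finite-dimensional algebra these lengths determine a finite module, by a theorem of Auslander [Bon]. Thus $E/\mathfrak m^lE\cong E'/\mathfrak m^lE'$ for every $l$.

For large $l$, any map $E\to E'/\mathfrak m^lE'$ agrees modulo $\mathfrak m$ with a map $E\to E'$, by Artin–Rees. Nakayama's lemma gives a surjection $E\to E'$, and symmetrically a surjection $E'\to E$. A surjective endomorphism of a finite module is bijective, so $E\cong E'$. ∎

## 5. A vector field that moves the point

We need one classification result. The *first prolongation* of a Lie algebra $\mathfrak g\subset\mathfrak{gl}(V)$ is
$$\mathfrak g^{(1)}=(V^*\otimes\mathfrak g)\cap(\operatorname{Sym}^2V^*\otimes V).$$
Cartan and Kobayashi–Nagano classified the irreducible complex linear Lie algebras with $\mathfrak g^{(1)}\neq0$ [KN]; the list is reproduced in [MS]. We use the following consequence.

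**(5.1)** *If $\mathfrak g$ is semisimple, $V$ is irreducible and $\mathfrak g^{(1)}\ne0$, then $\mathfrak g=\mathfrak{sl}(V)$ or $\mathfrak g=\mathfrak{sp}(V)$, with $\dim V\ge2$.*

All other entries of the list contain the scalars. In the two cases of (5.1), zero is not a weight of $V$.

**Proposition 5.2.** *Let $(X,x)$ be a normal germ of dimension $n\ge2$ with a finite surjection $\pi\colon(Y,0)\to(X,x)$ from a smooth germ. Suppose that $X$ has no nontrivial quasi-étale cover and satisfies $(*)$. Then some derivation $\theta$ of $R$ satisfies $\theta(\mathfrak m)\not\subset\mathfrak m$.*

*Proof.* Put $U=X_{\rm reg}$ and $V=\mathbb C^n$. Consider the reductive algebraic subgroups of $\mathrm{GL}(V)$ to which the frame bundle of $U$ reduces holomorphically, after shrinking $X$. Choose a minimal one, $H$, and a reduction $\mathcal P\to U$. The finite cover $\mathcal P/H^\circ\to U$ extends to a finite normal cover of $X$, so it has a section near $x$. By minimality, $H$ is connected.

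For a representation $W$ of $H$, let $E_W$ be the associated bundle on $U$. Since $H$ is reductive, $W$ is a summand of a sum of mixed tensor powers of $V$. Hence the direct image of $E_W$ on $X$ is coherent and reflexive. Denote its stalk at $x$ by $\Gamma(W)$. Projecting to the invariants and evaluating at $x$ defines a map
$$\operatorname{ev}\colon\Gamma(W)\to W^H\otimes R\to W^H .$$

**Step 1: $\operatorname{ev}$ respects tensor products.** Suppose first that $W^H=0$, and let $s\in\Gamma(W)$. View $s$ as an equivariant map $\mathcal P\to W$. The induced map $U\to W/\!\!/H$ extends to $X$ by normality. Let $Hw$ be the closed orbit over the image of $x$. Its stabiliser $H_w$ is reductive.

By Luna's slice theorem [Lun], the preimage in $W$ of a small analytic neighbourhood of this point of $W/\!\!/H$ admits an equivariant holomorphic map to $H/H_w$. Composing with $s$ reduces $\mathcal P$ to $H_w$ near $x$. Minimality forces $H_w=H$, so $w=0$. Therefore every invariant polynomial without constant term, evaluated on $s$, vanishes at $x$.

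Now let $s\in\Gamma(W)$ and $s'\in\Gamma(W')$ be arbitrary. Apply the last statement to the pair formed by their non-invariant components, and to invariant bilinear forms. This gives $\operatorname{ev}(s\otimes s')=\operatorname{ev}(s)\otimes\operatorname{ev}(s')$.

It follows that
$$\operatorname{ev}\colon\operatorname{Hom}_R(\Gamma(W),\Gamma(W'))=\Gamma(W^*\otimes W')\to\operatorname{Hom}_H(W,W')$$
preserves identities and compositions, and is compatible with traces. We draw two conclusions.

* If $\Gamma(W)\cong\Gamma(W')$, then $W\cong W'$.
* If $W$ is irreducible, then $\Gamma(W)$ is indecomposable. Indeed, an idempotent $e$ has rank $\operatorname{tr}\operatorname{ev}(e)$, which is $0$ or $\dim W$ by Schur's lemma.

**Step 2: if the reflexive extension of $\pi^*E_W$ to $Y$ is free, then $H$ acts trivially on $W$.** The hypothesis passes to all tensor powers of $W$. By the trace, each $\Gamma(W^{\otimes l})$ is then a direct summand of a finite sum of copies of the $R$-module $S$. The Krull–Schmidt theorem holds for finite modules over the henselian ring $R$. By Step 1, only finitely many irreducible representations occur in all the $W^{\otimes l}$ together. But if $W$ had a nonzero highest weight $\lambda$, then $l\lambda$ would be a highest weight of $W^{\otimes l}$ for every $l$. This proves Step 2.

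The hypothesis of Step 2 holds if $\dim W=1$, since $Y$ is smooth. So $H$ has no nontrivial characters, and is semisimple.

The hypothesis also holds if $E_W$ has a holomorphic connection. The pulled-back connection extends to the reflexive extension on $Y$. A coherent sheaf with a connection on a manifold is locally free, because its Fitting ideals are stable under all derivations.

**Step 3: nontrivial irreducible summands of $V$ have no zero weight.** Let $\mathfrak h=\operatorname{Lie}H$, and consider the Atiyah class [Ati]
$$\operatorname{at}(\mathcal P)\in H^1(U,E_{V^*\otimes\mathfrak h}).$$
Coordinate charts give local torsion-free connections on $U$. So this class is killed by the antisymmetrisation $V^*\otimes\mathfrak h\to\Lambda^2V^*\otimes V$. The kernel of this map is $\mathfrak h^{(1)}$, and the map is split injective on an invariant complement. Hence $\operatorname{at}(\mathcal P)$ comes from $H^1(U,E_{\mathfrak h^{(1)}})$.

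Let $\mathfrak s$ be a simple factor of $\mathfrak h$. If the projection $\mathfrak h^{(1)}\to V^*\otimes\mathfrak s$ were zero, then $E_{\mathfrak s}$ would have zero Atiyah class and hence a connection. This contradicts Step 2. So that projection is nonzero.

Write $V=\bigoplus V_a$ with each $V_a$ irreducible. Suppose $V_a$ is nontrivial, and choose $\mathfrak s$ acting nontrivially on it. There are $B\in\mathfrak h^{(1)}$, an index $b$ and $u\in V_b$ such that $B(u,\cdot)\in\mathfrak h$ has nonzero $\mathfrak s$-component. This element acts nontrivially on $V_a$, because the kernel of the action on $V_a$ is a sum of other simple factors.

So $B(u,u')\neq0$ for some $u'\in V_a$. By symmetry $B(u,u')\in V_a\cap V_b$, which forces $b=a$. The image of $\mathfrak h$ in $\mathfrak{gl}(V_a)$ therefore has nonzero prolongation. By (5.1), zero is not a weight of $V_a$.

**Step 4: conclusion.** By $(*)$ and Step 1, $\Lambda^{\rm even}V^*\cong\Lambda^{\rm odd}V^*$. Thus $\prod_\lambda(1-e^{-\lambda})=0$ in the character ring of a maximal torus, where $\lambda$ runs over the weights of $V$. This ring is a domain, so some weight is zero. By Step 3, $V$ has a trivial summand. We obtain a vector field $\theta$ and a $1$-form $\alpha$ on $U$ with $\alpha(\theta)=1$. By normality, $\theta$ is a derivation of $R$.

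Suppose $\theta(\mathfrak m)\subset\mathfrak m$. Then the flow of $\theta$ fixes $x$. It lifts to the normalised blow-up $X_1$ of $x$ and preserves the exceptional divisor. Let $Y_1$ be the normalised main component of $X_1\times_XY$, and let $D\subset Y_1$ be a prime divisor over $x$.

Near a general point of $D$, the finite map $Y_1\to X_1$ has the form $(s,z)\mapsto(s^e,z)$, with $D=\{s=0\}$. So $\theta$ lifts there to a holomorphic vector field tangent to $D$. The form $\pi^*\alpha$ is holomorphic on $Y$, and $D$ maps to the point $0\in Y$. Hence $\alpha(\theta)$ vanishes along $D$, contradicting $\alpha(\theta)=1$. ∎

## 6. Symplectic reduction

**Proposition 6.1.** *Let $f\colon M\to X$ be a Lagrangian fibration with $n\ge2$, and let $y\in X$. Suppose there is $t\in\mathcal O_{X,y}$ such that $t\circ f$ has no critical point on $f^{-1}(y)$. Then $(X,y)$ is the quotient of a germ $X^\flat\times(\mathbb C,0)$ by a finite group, where $X^\flat$ is the base of a Lagrangian fibration and $\dim X^\flat=n-1$.*

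The proof combines the classical construction of action variables with a circle-valued moment map, as in [McD].

*Proof.* Let $F=\bigcup F_j$ be the reduced fibre over $y$, decomposed into irreducible components. Shrink $X$ so that all classes in $H^1(F,\mathbb Z)$ extend to $M$. Let $A$ be a fibre over $X^\circ$.

**Step 1: there are $\eta,\eta'\in H^1(M,\mathbb Z)$ with $\int_A\eta'\wedge\eta\wedge\omega^{n-1}\ne0$.**

Let $\widetilde F=\coprod\widetilde F_j$ be the union of functorial resolutions of the components. The field $\xi=\xi_t$ has no zero on $F$, and it lifts to a field without zeros on $\widetilde F$. A holomorphic vector field on a projective manifold that is annihilated by all holomorphic $1$-forms has a zero [CL]. So $\widetilde F_j$ carries a holomorphic $1$-form $\alpha$ with $\alpha(\xi)=1$. Contracting the identity $\alpha\wedge\omega^n=0$ with $\xi$ gives
$$n\int_{\widetilde F_j}\alpha\wedge\iota_\xi\omega\wedge\omega^{n-1}=\int_{\widetilde F_j}\omega^n>0 .$$
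Hence the Dolbeault class $[\iota_\xi\omega]\in H^1(M,\mathcal O_M)$ has nonzero image in $H^1(\widetilde F,\mathcal O)$.

Extend $\widetilde F\to F$ to a smooth proper hypercovering $F_\bullet$. The map $H^1(M,\mathcal O)\to H^1(\widetilde F,\mathcal O)$ factors through $H^1(F_\bullet,\mathcal O)$. This last group is the degree zero graded piece of the Hodge filtration on $H^1(F,\mathbb C)$ [Del]. Therefore the image of $H^1(F,\mathbb Q)\to H^1(\widetilde F,\mathbb Q)$ is a nonzero Hodge substructure. Choose $\zeta\in H^1(M,\mathbb C)$ whose pullback to $\widetilde F$ is the class of a nonzero holomorphic $1$-form.

Composing $f$ with a finite map $(X,y)\to(\mathbb C^n,0)$ gives a flat family. It shows that $[A]=\sum m_j[F_j]$ in $H_{2n}(M,\mathbb Q)$, with all $m_j>0$. Thus
$$\sqrt{-1}\int_A\zeta\wedge\bar\zeta\wedge\omega^{n-1}>0 .$$
Step 1 follows by bilinearity.

**Step 2: a circle action.** Represent $\eta$ and $\eta'$ by closed real forms. On $X_{\rm reg}$, the push-forward $f_*(\sigma\wedge\eta\wedge\omega^{n-1})$ is a closed current of type $(1,0)$, hence a closed holomorphic $1$-form. By (2.2), it equals $dh$ for some $h\in\mathcal O_{X,y}$ with $h(y)=0$.

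Let $A$ lie over $b\in X^\circ$, and let $\gamma\in H_1(A,\mathbb Z)\subset\operatorname{Lie}A$ be Poincaré dual to $\eta\wedge\omega^{n-1}|_A$. Since $\sigma|_A=0$, we have
$$dh(\partial)=\pm\int_\gamma\iota_\partial\sigma\qquad\text{for }\partial\in T_bX .$$
So $\xi_h|_A$ is the constant vector field $\pm\gamma$. The time-one flow of $\xi_h$ is the identity over $X^\circ$, hence on all of $M$.

The real-time flow of $\xi_h$ is therefore a circle action by biholomorphisms. Let $v$ be its real generator, and let $J$ be the complex structure of $M$. Average $\omega$ and $\eta'$ over the circle, which does not change their classes. Then $\eta'(v)$ is constant, and it is nonzero by Step 1. In particular $\xi_h$ has no zeros, so $h\circ f$ is a submersion.

The form $\iota_v\omega$ is now closed. Its period on a loop is, up to sign, the integral of $\omega$ over the torus swept out by that loop, which is an integer. So there is a smooth map
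$$\Psi=(\mu,\mu')\colon M\to\mathbb R^2/\mathbb Z^2,\qquad d\mu=\iota_v\omega,\quad d\mu'=\eta' .$$
We have $d\mu(v)=0$, $d\mu(Jv)>0$ and $d\mu'(v)\ne0$. Hence $\Psi$ restricts to a local diffeomorphism on every leaf of the holomorphic foliation generated by $\xi_h$.

**Step 3: a finite cover.** On each fibre $A$ over $X^\circ$, the map $\Psi$ is a proper submersion, hence a fibre bundle. So $\Lambda=\Psi_*\pi_1(A)$ has finite index in $\mathbb Z^2$. It does not depend on $A$.

Pull back the covering $\mathbb R^2/\Lambda\to\mathbb R^2/\mathbb Z^2$ to a Galois étale cover $M'\to M$, and take the Stein factorisation $M'\to X'\to X$. Then $M'\to X'$ is a Lagrangian fibration. For $y'$ over $y$, the germ $(X,y)$ is the quotient of $(X',y')$ by a finite group.

We may therefore replace $f$ by the germ of $M'\to X'$ at $y'$. We pull back $h$, $v$ and $\omega$, and we replace $\Psi$ by its lift to $\mathbb R^2/\Lambda$. The periodicity of $v$ will not be used again. Now $\Psi|_A$ is surjective on fundamental groups, so its fibres are connected.

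**Step 4: the reduced fibration.** Since $h\circ f$ is a submersion, we can choose the slice (2.2) so that $h\circ\pi$ is a coordinate $y_1$ on $Y$. The derivation
$$r\mapsto\frac1{\deg\pi}\operatorname{Tr}\Big(\frac{\partial(r\circ\pi)}{\partial y_1}\Big)$$
of $\mathcal O_{X,y}$ sends $h$ to $1$. By (2.6), $X\cong X^\flat\times(\mathbb C,0)$, where $X^\flat=\{h=0\}$. In particular $X^\flat$ is normal.

Put $M_0=f^{-1}(X^\flat)$ and $M^\flat=M_0\cap\Psi^{-1}(0)$. The hypersurface $M_0$ is smooth, and the kernel of $\sigma|_{M_0}$ is spanned by $\xi_h$. Its local leaf spaces are therefore holomorphic symplectic manifolds of dimension $2n-2$, and $f$ descends to them.

By Step 2, $M^\flat$ is a closed real submanifold of $M_0$ of codimension two, transverse to the leaves. It maps by local diffeomorphisms to the local leaf spaces. This gives it a complex structure and a holomorphic symplectic form, for which
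$$f^\flat=f|_{M^\flat}\colon M^\flat\to X^\flat$$
is holomorphic and proper. The inclusion $M^\flat\subset M$ need not be holomorphic.

Locally, a fibre of $f|_{M_0}$ is the product of a fibre of $f^\flat$ with a disc in a leaf. So the fibres of $f^\flat$ have pure dimension $n-1$ and are Lagrangian.

By generic smoothness of $M_0\to X^\flat$, and because $h\circ f$ is a submersion, a general point of $X^\flat$ lies in $X^\circ$. By Step 3, the general fibre of $f^\flat$ is nonempty and connected. Every component of $M^\flat$ dominates $X^\flat$ for dimension reasons. Since $X^\flat$ is normal, Stein factorisation shows that $f^\flat$ is surjective with connected fibres.

It remains to prove local projectivity. Let $z\in M^\flat$, and let $Q\subset T_zM_0$ be the orthogonal complement of the complex line $\langle v,Jv\rangle$. By the definition of the complex structure on $M^\flat$, the projection $T_zM^\flat\to Q$ is a complex linear isomorphism. Moreover,
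$$T_zM^\flat\subset T_zM_0\cap\ker d\mu=Q\oplus\mathbb Rv,$$
and $v$ lies in the kernel of $\omega$ on this space. So $\omega|_{T_zM^\flat}$ is the pullback of the positive $(1,1)$-form $\omega|_Q$. Thus $\omega|_{M^\flat}$ is a Kähler form with integral class, and (2.1) applies. ∎

## 7. Proof of Theorem 1.1

### Part (a)

We use induction on $n$. A normal curve is smooth, so let $n\ge2$. By (2.3) and (2.4), we may assume that $(X,x)$ has no nontrivial quasi-étale cover.

Corollary 4.2 and Proposition 5.2 give a vector field $\theta$ and a function $t\in\mathfrak m$ with $\theta(t)(x)\ne0$. Let $C$ be the local orbit of $x$ under $\theta$. Then $t(C)$ contains an open subset of $\mathbb C$. By Sard's theorem, there is $y\in C$ such that $t(y)$ is a regular value of $t\circ f$.

By Proposition 6.1, the induction hypothesis and (2.4), $(X,y)$ is a quotient singularity. The flow of $\theta$ identifies $(X,x)$ with $(X,y)$. Finally, the Chevalley–Shephard–Todd theorem lets us take the group without reflections. ∎

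### Part (b)

The cover $X'=(\mathbb C^n,0)\to X$ is quasi-étale. By (2.3), there is a $G$-equivariant Lagrangian fibration $f'\colon M'\to X'$, with $G$ acting freely and symplectically on $M'$. In this situation [MX, Theorem 3.1] states that $\det(1-g)=0$ for all $g\in G$.

As $G$ has no reflections, $\operatorname{Sing}X$ is the image of the union of the fixed spaces of the elements $g\ne1$. Each of these spaces has positive dimension, so $x$ is not an isolated singular point. ∎

### Part (c)

The argument is modelled on the monodromy bounds for Coulomb branch scaling dimensions in [CC]. We keep the fibration $f'$. Over $X'^\circ$, the lattices $H_1(A_b,\mathbb Z)\subset T^*_bX'$ form a local system of holomorphic $1$-forms. It is $G$-invariant because $G$ preserves $\sigma$.

Let $g\in G$ have an eigenvalue of order $r$, and put $m=|G|$. Replace $g$ by a power so that this eigenvalue becomes $e^{2\pi i/r}$. In suitable linear coordinates $x_j$,
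$$g=\operatorname{diag}(e^{2\pi ik_j/m}),\qquad k_j\in\mathbb Z_{>0},\quad k_1=m/r .$$
For general nonzero constants $c_j$, the arc $c(z)=(c_jz^{k_j})_j$ maps a small punctured disc into $X'^\circ$. It satisfies $c(e^{2\pi i/m}z)=g\,c(z)$.

The pulled-back local system and its map to $1$-forms therefore descend to the punctured disc with coordinate $s=z^m$. A basis gives multivalued $1$-forms $a_1,\dots,a_{2n}$ in $s$, with a monodromy matrix $T\in\mathrm{GL}_{2n}(\mathbb Z)$. By the monodromy theorem, some power $T^e$ with $m\mid e$ is unipotent. Put $z=w^{e/m}$, so that $s=w^e$.

On the family over the punctured $w$-disc, $\vartheta=\iota_{\partial/\partial w}\sigma$ is a holomorphic section of the Hodge bundle $H^{1,0}$. Its periods are $\pm a_j/dw$. Its Hodge norm is square integrable near $w=0$. Indeed, up to a constant, the integral of $\|\vartheta\|^2$ equals that of $\sigma\wedge\bar\sigma\wedge\omega^{n-1}$ over the total space, which is finite by properness.

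For unipotent monodromy, a square integrable section of $H^{1,0}$ extends holomorphically to the canonical extension [Sch, Kaw]. So its periods are polynomials in $\log w$ with holomorphic coefficients. Hence
$$(a_1,\dots,a_{2n})=\sum_{\rho\in\frac1e\mathbb Z_{>0}}\ \sum_{l}C_{\rho,l}\,s^\rho(\log s)^l\,\frac{ds}s,\qquad C_{\rho,l}\in\mathbb C^{2n},$$
with $l$ bounded.

Take the least $\rho$ that occurs, and for it the largest $l$. Then $C_{\rho,l}$ is an eigenvector of $T$ with eigenvalue $e^{2\pi i\rho}$. The denominator $N$ of $\rho$ therefore satisfies $\varphi(N)\le2n$. This gives $\rho\ge1/N_n$.

On the other hand, the vector field $\xi_{x_1}$ is bounded near $f'^{-1}(0)$, and $\vartheta(\xi_{x_1})=\pm\,d(x_1\circ c)/dw$. Here $x_1\circ c=c_1s^{1/r}$. The fibres have constant volume, so
$$\Big|\frac{d(s^{1/r})}{dw}\Big|\le C\|\vartheta\|\le C'\max_j\Big|\frac{a_j}{dw}\Big|$$
for some constants $C,C'$. The second inequality follows from the Riemann bilinear relations. Letting $w\to0$ along a ray gives $\rho\le1/r$. Hence $r\le N_n$.

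The exponent of $G$ therefore divides $N_n!$. By Jordan's theorem, $G$ has an abelian subgroup of index bounded in terms of $n$. That subgroup is diagonalisable, so its order is at most $(N_n!)^n$. Thus $|G|$ is bounded in terms of $n$. There are finitely many groups of bounded order, and each has finitely many $n$-dimensional representations up to isomorphism. So only finitely many germs $\mathbb C^n/G$ occur. ∎
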